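\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{MainTh}{Theorem}
\newtheorem{MainCor}{Corollary}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\hyp}{\mathbf{H}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}

\title{Bending Deformations of Anti-de Sitter 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mess's bending conjecture: a non-Fuchsian maximal globally hyperbolic anti-de Sitter 3-manifold over a closed surface of genus at least two is determined by the bending laminations of its convex core. Equivalently, the composition of two left earthquakes along filling laminations has only one fixed point in Teichm\"uller space. The fixed point is nondegenerate, and scaling the bending down to zero deforms the manifold analytically to a Fuchsian one.
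\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

An anti-de Sitter 3-manifold is a Lorentzian 3-manifold of constant curvature $-1$. In this paper an \emph{AdS manifold} means one which is oriented, time oriented and maximal globally hyperbolic, with a Cauchy surface marked by a fixed closed oriented surface $S$ of genus at least two. Mess \cite{Mess} discovered that these behave much like quasi-Fuchsian manifolds. Each has a convex core. If the core is a totally geodesic surface, the manifold is called Fuchsian. Otherwise the core is bounded by two hyperbolic surfaces, bent along measured laminations $\lambda_+$ and $\lambda_-$ which fill $S$. When the leaves are closed, the double of the core is a Lorentzian cone-manifold, and the weights measure its singularity.

Mess asked whether $(\lambda_+,\lambda_-)$ determines the manifold. Bonsante and Schlenker \cite{BS} proved that every filling pair is realized. They conjectured that the realization is unique, and proved this for small laminations. Danciger, Maloni and Schlenker \cite{DMS} solved the corresponding problem for ideal polyhedra. In hyperbolic geometry the question is Thurston's. It was settled for closed leaves by Bonahon and Otal \cite{BO}, using cone-manifolds, and in general by Dular and Schlenker \cite{DS1}; see also \cite{DS2}. These hyperbolic results rest on Riemannian rigidity theorems, such as that of Hodgson and Kerckhoff \cite{HK}, whose proofs do not carry over directly to Lorentzian signature.

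Mess's question can be stated within the Teichm\"uller space $\T$ of $S$. Let $E_\lambda:\T\to\T$ be the left earthquake along a measured lamination $\lambda$, and let $\ell_\lambda$ be its length function. Our main result is the following.

\begin{MainTh}
Let $\lambda$ and $\mu$ be measured laminations which fill $S$. For every $t>0$ the map $E_{t\mu}\circ E_{t\lambda}$ has exactly one fixed point $x(t)\in\T$, and its differential at $x(t)$ has no positive real eigenvalue. The path $x(t)$ extends real analytically to $t\in[0,\infty)$, and $x(0)$ is the minimum point of $\ell_\lambda+\ell_\mu$.
\end{MainTh}

The existence of the fixed point is the theorem of \cite{BS}. What we add is uniqueness and nondegeneracy for all $t$. The first consequence answers Mess's question.

\begin{MainCor}\label{Bending}
Two non-Fuchsian AdS manifolds with the same bending laminations $(\lambda_+,\lambda_-)$ are isometric, by an isometry respecting the markings. The bending laminations give a homeomorphism from the space of non-Fuchsian AdS manifolds onto the space of filling pairs. Each such manifold is joined to a Fuchsian one by an analytic family with bending laminations $(t\lambda_+,t\lambda_-)$, $0\le t\le1$.
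\end{MainCor}

The second concerns smooth boundaries. By Barbot, B\'eguin and Zeghib \cite{BBZ}, for each $K<-1$ an AdS manifold contains exactly one convex Cauchy surface $S_+(K)$ of constant curvature $K$ in the future of the core, and exactly one $S_-(K)$ in its past. Bonsante, Mondello and Schlenker \cite{BMS2} showed that the metrics on such a pair can be prescribed, and left uniqueness open.

\begin{MainCor}\label{KSurfaces}
Fix $K_+,K_-<-1$. An AdS manifold is determined by the isotopy classes of the third fundamental forms of $S_+(K_+)$ and $S_-(K_-)$. It is also determined by those of their induced metrics.
\end{MainCor}

One step of our argument resembles Kojima's proof \cite{Kojima} of global rigidity for hyperbolic cone-manifolds. He treats the angle as a parameter and deforms to a special structure where rigidity is known. The deformation can be continued by local rigidity, and monotonicity in the angle forbids a first degeneration. For us the special structures are the Fuchsian ones. Local rigidity is not available in advance, so we use a deformation argument to prove it.

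What we carry along the deformation is an inequality. In shear coordinates, where the Weil--Petersson form $\omega$ is constant, it reads
\begin{equation}\label{Key}
\omega(v,dE_\lambda(v))\ge0 \qquad\text{for every tangent vector } v.
\end{equation}
We prove it first for the landslides of \cite{BMS1}, which are smooth analogues of earthquakes depending on an angle. It is evident at the Fuchsian locus, its strict form is an open condition, and monotonicity in the angle prevents it from degenerating. Since \eqref{Key} has a sign, it can be integrated along segments, and so it gives global rigidity together with local rigidity.

Several ingredients have earlier sources. Convexity of length in shear coordinates is due to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS}, with extensions by Th\'eret \cite{Theret} and Gendulphe \cite{Gendulphe}. We prove the form we need. The Hamiltonian of the landslide is shown in \cite{BMS2} to be convex along Weil--Petersson geodesics, and the trace norm argument by which we treat it in shear coordinates is close to one in \cite{BMS3}. Positive symplectic paths go back to Krein; see \cite{Ekeland}. Approximating the boundary of the core by constant curvature surfaces is also the first step of \cite{DS1}.

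Section 1 collects the facts on earthquakes which we use, and one lemma of linear algebra. Section 2 computes second variations in shear coordinates. Section 3 contains the deformation argument for landslides. In Section 4 we pass to earthquakes and prove the Theorem and the Corollaries.


\section{Earthquakes}

This section fixes notation, translates bending into earthquakes, and isolates the mechanism which will rule out degeneration.

\subsection{Preliminaries}

Let $\ML$ be the space of measured laminations on $S$ and $i$ the intersection number. A pair $\lambda,\mu$ \emph{fills} $S$ if $i(\lambda,\eta)+i(\mu,\eta)>0$ for all nonzero $\eta\in\ML$. The maps $E_{t\lambda}$, $t\in\R$, form a flow, negative times giving right earthquakes. For a symplectic form $\omega$ and a function $H$, we define the vector field $X_H$ by $\omega(\,\cdot\,,X_H)=dH$. We use the following standard facts.

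\begin{enumerate}
\item[(E1)] The function $\ell_\lambda$ is real analytic. If $\lambda_n\to\lambda$, then $\ell_{\lambda_n}\to\ell_\lambda$ locally uniformly with all derivatives \cite{Kerckhoff85}.
\item[(E2)] There is a nonzero constant multiple $\omega$ of the Weil--Petersson form such that $E_{t\lambda}$ is the flow of $X_{\ell_\lambda}$ for every $\lambda$ \cite{Wolpert, Kerckhoff85}. We fix this $\omega$.
\item[(E3)] The map $(x,\lambda)\mapsto(x,E_\lambda(x))$ is a homeomorphism from $\T\times\ML$ to $\T\times\T$. This is Thurston's earthquake theorem \cite{Kerckhoff83}.
\item[(E4)] If $\lambda,\mu$ fill $S$, then $\ell_\lambda+\ell_\mu$ has a unique minimum point \cite{Kerckhoff92}.
\end{enumerate}

\subsection{Convex Cores}

The holonomy of an AdS manifold is a pair of Fuchsian representations, and so defines two points $x,y\in\T$. With a suitable order of the factors we have the following; see also \cite{BS}.

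\begin{Th}[Mess \cite{Mess}]\label{MessTh}
The pair $(x,y)$ identifies the space of AdS manifolds with $\T\times\T$, and the Fuchsian ones with the diagonal. If $x\neq y$, the bending laminations fill $S$ and satisfy
\[
y=E_{2\lambda_+}(x),\qquad x=E_{2\lambda_-}(y).
\]
\end{Th}

By (E3) these two equations characterize $\lambda_\pm$. So the AdS manifolds with bending laminations $(\lambda_+,\lambda_-)$ correspond bijectively to the fixed points of $E_{2\lambda_-}\circ E_{2\lambda_+}$.

\begin{Th}[Bonsante--Schlenker \cite{BS}]\label{Existence}
If $\lambda,\mu$ fill $S$, then $E_\mu\circ E_\lambda$ has a fixed point in $\T$.
\end{Th}

\subsection{Positive Paths}

Let $(\HH,\omega)$ be a symplectic vector space.

\begin{Def}
A smooth path $A_t$ of linear symplectic maps of $\HH$ is \emph{positive} if $\omega(A_tv,\dot A_tv)>0$ for all $t$ and all $v\ne0$.
\end{Def}

For a function $H$ on an open subset of $\HH$ we have
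\begin{equation}\label{HessEq}
\omega(w,dX_H(v))=\Hess H(w,v).
\end{equation}
Suppose that $A_0=1$ and $\dot A_t=(dX_{H_t})_{x_t}\circ A_t$ for some functions $H_t$ and points $x_t$. Then $A_t$ is symplectic by \eqref{HessEq}, and the path is positive if every $\Hess H_t$ is positive definite.

\begin{Lem}\label{NoDegeneration}
Let $A_t$ be a positive path on an open interval, and put $Q_t(v)=\omega(v,A_tv)$. If every $Q_t$ is positive semidefinite, then every $Q_t$ is positive definite.
\end{Lem}

\begin{proof}
Suppose that $Q_s(v)=0$ with $v\neq0$. Then $v$ lies in the kernel of the semidefinite form $Q_s$, so for all $w$,
\[
0=\omega(w,A_sv)+\omega(v,A_sw)=\omega(w,A_sv-A_s^{-1}v).
\]
Hence $A_s^2v=v$, and there is $u\neq0$ with $A_su=\pm u$. Now $Q_s(u)=0$, while $\dot Q_s(u)=\pm\omega(A_su,\dot A_su)\neq0$. Thus $Q_t(u)<0$ for some $t$ near $s$, contrary to the assumption.
\end{proof}


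\section{Shear Coordinates}

In this section we study straight lines in shear coordinates. Along such a line the ideal triangles slide against each other, so velocities measured in the triangles are discontinuous. The point is that accelerations are continuous.

\subsection{Spiraling Laminations}

Choose a pants decomposition of $S$ and orient its curves $\gamma_j$. Cut each pair of pants into two ideal triangles by three geodesics which join distinct boundary components and spiral onto them in the direction of their orientations. Together with the $\gamma_j$, these geodesics form a maximal lamination $\nu$. The lifts of the triangles to the universal cover are called \emph{plaques}.

The \emph{fan} of a lift of $\gamma_j$ is the set of plaques having its forward endpoint as a vertex. To describe a fan we use the upper half plane $\hyp^2=\{(p,q)\mid q>0\}$, and place the lift on the axis $p=0$, directed upward. A plaque $P$ of the fan then has one vertex at $\infty$, and its other two vertices bound an interval $I_P\subset\R$. These intervals tile $\R-\{0\}$ and accumulate at $0$ from both sides. Every point of a lifted leaf has a neighborhood contained in the closure of the union of some fan.

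\begin{Th}[Bonahon \cite{Bonahon}, S\"ozen--Bonahon \cite{SB}]\label{Shear}
The shear cocycle is a real analytic diffeomorphism from $\T$ onto an open convex cone in the vector space $\HH$ of transverse cocycles for $\nu$. It carries the Weil--Petersson form to a form with constant coefficients.
\end{Th}

We identify $\T$ with this cone and all its tangent spaces with $\HH$. Hessians of functions on $\T$ refer to this linear structure.

If $P,P'$ belong to one fan, the horocycles running from $P$ to $P'$ are horizontal, and the shear between the two plaques is $\pm\log(|I_P|/|I_{P'}|)$. These quantities are therefore linear functions on $\HH$. As $P,P'$ and the fan vary they span the dual of $\HH$, because a transverse arc can be cut into short arcs each of which lies in the closure of one fan.

\subsection{Acceleration}\label{AccSection}

Fix $x\in\T$ and $v\in\HH$. Let $h_t$ be a smooth family of hyperbolic metrics representing $x+tv$, with a smooth family of developing maps $D_t$. For a plaque $P$, let $C_{P,t}$ be the isometry of $\hyp^2$ which carries the developed image of $P$ at time $0$ to that at time $t$, vertex to vertex.

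Let $f_t:N\to S$ be a smooth family of maps. We assume either that $N=S$ and $f_0$ is the identity, or that $N$ is a circle and $f_0$ parameterizes a simple closed $h_0$-geodesic other than the $\gamma_j$. In both cases $f_0^{-1}(\nu)$ has measure zero. Near a point which $f_0$ sends into $P$ we put, after lifting,
\[
c_t=C_{P,t}^{-1}\circ D_t\circ f_t .
\]
This is a smooth family of maps into the fixed space $\hyp^2$, and it induces the metrics $f_t^*h_t$. Its velocity $\xi=\partial_tc$ and acceleration $a=\nabla_t\partial_tc$ at $t=0$ define vector fields along $f_0$, away from $f_0^{-1}(\nu)$. They do not depend on the choice of developing maps.

Given a fan, normalize $D_t$ as in the previous subsection, and so that one of the intervals has constant length. By linearity, the length of $I_P$ at time $t$ is $e^{t\alpha_P}|I_P|$ for some number $\alpha_P$. Let $\alpha$ be the step function equal to $\alpha_P$ on $I_P$. The deck transformation along the axis changes all $\alpha_P$ by the same constant, so
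\[
|\alpha(p)|\le \text{const}\cdot(1+|\log|p||).
\]
For the same reason, if $\alpha$ is constant near $0$ then it is constant. If this happens for every fan, then $v=0$.

\begin{Lem}\label{Acceleration}
The field $a$ extends to a continuous field of Sobolev class $W^{1,1}$ on $N$. In the coordinates of a fan, the same is true locally of $\xi+\alpha\, q\,\partial_q$.
\end{Lem}

\begin{proof}
It suffices to work in a fan. Put $Z_t(p)=\int_0^pe^{t\alpha}$. Then $C_{P,t}$ is the similarity of ratio $e^{t\alpha_P}$ which agrees with $Z_t$ on $I_P$. Write $D_t\circ f_t=(p_t,q_t)$ and $(p,q)=(p_0,q_0)$. These are smooth functions on $N$, and
\[
c_t=\bigl(p+e^{-t\alpha}(p_t-Z_t(p)),\; e^{-t\alpha}q_t\bigr),\qquad \alpha=\alpha(p).
\]
The covariant acceleration of a path $(u,w)$ in $\hyp^2$ is
\[
\bigl(\ddot u-2\dot u\dot w/w,\;\ddot w+(\dot u^2-\dot w^2)/w\bigr).
\]
Substituting, we find at $t=0$
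\begin{align*}
\xi&=\bigl(\dot p-\dot Z,\;\dot q-\alpha q\bigr),\\
a&=\Bigl(\ddot p-\ddot Z-\frac{2(\dot p-\dot Z)\dot q}{q},\;\;
\ddot q+\frac{(\dot p-\dot Z)^2-\dot q^2}{q}\Bigr),
\end{align*}
where $\dot Z=\int_0^p\alpha$ and $\ddot Z=\int_0^p\alpha^2$. All terms of $a$ containing the factor $\alpha(p)$ have canceled. By the logarithmic bound, $\dot Z$ and $\ddot Z$ are locally absolutely continuous in $p$. Finally $p$ is a local coordinate function on $N$. When $N$ is a circle, this is because no lift of $f_0$ is vertical.
\end{proof}

\subsection{Lengths}

We say that $\nu$ is \emph{adapted} to $\lambda$ if $i(\lambda,\gamma_j)>0$ for all $j$. Every $\lambda\neq0$ admits such a $\nu$. Indeed, choose a pseudo-Anosov map whose attracting lamination has positive intersection with $\lambda$, and apply a high power of it to any pants decomposition.

\begin{Prop}\label{LengthConvex}
For every $\lambda\in\ML$ the form $\Hess\ell_\lambda$ is positive semidefinite. If $\nu$ is adapted to $\lambda$, it is positive definite at every point of $\T$.
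\end{Prop}

\begin{proof}
Let $\gamma$ be a simple closed curve other than the $\gamma_j$. Let $f_t$ parameterize its $h_t$-geodesic, with $f_0$ of unit speed. Let $T$ and $n$ be the unit tangent and normal of $f_0$, and put $V=\langle\xi,n\rangle$. By the second variation formula for $c_t$, away from $\nu$ the second $t$-derivative of the speed is $V'^2+V^2+\langle a,T\rangle'$. The last term integrates to zero by Lemma~\ref{Acceleration}. Thus
\begin{equation}\label{LengthHess}
\Hess\ell_\gamma(v,v)=\int_\gamma (V'^2+V^2)\,ds,
\end{equation}
where $V'$ denotes the derivative away from $\nu$. Weighted curves of this kind are dense in $\ML$, so (E1) gives the first assertion.

Now let $\nu$ be adapted to $\lambda$, and fix a fan. Some lifted leaf of the support of $\lambda$ crosses the axis $p=0$. Take a disk about the crossing point which embeds in $S$ and lies in the closure of the fan. Choose $\varepsilon>0$ and a small open neighborhood $O$ of this leaf in the space of geodesics, so that each geodesic of $O$ crosses the strip $|p|\le\varepsilon$ inside the disk, uniformly transversely to the vertical lines.

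Let $\beta$ be the crossing arc of a lift of $\gamma$ which belongs to $O$. On $\beta$ the function $\kappa=\langle q\partial_q,n\rangle$ is bounded away from zero and has bounded derivative. By Lemma~\ref{Acceleration}, $W=V/\kappa+\alpha$ is absolutely continuous, and $W'=(V/\kappa)'$ almost everywhere. Apply the Poincar\'e inequality to $W$ and use $\alpha=W-V/\kappa$. This gives
\[
\delta:=\inf_{m\in\R}\int_{-\varepsilon}^{\varepsilon}|\alpha-m|^2\,dp\;\le\; C\int_\beta(V'^2+V^2)\,ds,
\]
with $C$ independent of $\gamma$ and of the lift.

Distinct lifts in $O$ give disjoint arcs of $\gamma$. So \eqref{LengthHess} is at least $\delta/C$ times the number of these lifts. Let weighted curves converge to $\lambda$. The corresponding measures on the space of geodesics converge weakly, and $O$ is open, so (E1) yields
\[
\Hess\ell_\lambda(v,v)\ge \lambda(O)\,\delta/C,\qquad\text{where } \lambda(O)>0 .
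\]
If the left side vanishes, then $\alpha$ is constant near $0$. This holds for every fan, and so $v=0$.
\end{proof}


\section{Landslides}

In this section we prove the strict form of \eqref{Key} for landslides. The lamination $\nu$ is any one of those constructed in Section 2.

\subsection{Brief Outline}

Let $g$ be a hyperbolic metric on $S$, with Levi-Civita connection $\nabla$ and complex structure $J$. An endomorphism $e$ of $TS$ is \emph{Codazzi} if $d^\nabla e=0$. If $e$ is also invertible, the metric $g(e\,\cdot,e\,\cdot)$ has Levi-Civita connection $e^{-1}\nabla e$, and hence curvature $-1/\det e$.

By the theorem of Labourie \cite{Labourie} and Schoen \cite{Schoen} on minimal Lagrangian maps, each $x\in\T$ is represented by $h=g(b\,\cdot,b\,\cdot)$ for a unique self-adjoint, positive definite, Codazzi endomorphism $b$ with $\det b=1$. It depends smoothly on $x$. Put
\[
e_\tau=\cos\tau\; b+\sin\tau\; J,\qquad h_\tau=g(e_\tau\cdot,e_\tau\cdot).
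\]
Since $e_\tau$ is Codazzi with determinant one, $h_\tau$ is hyperbolic.

\begin{Def}
The \emph{landslide} relative to $g$ is the map $L^g_\tau:\T\to\T$ given by $L^g_\tau(x)=[h_\tau]$. We also put $F_g(x)=\int_S\tr b\;dA_g$.
\end{Def}

In the notation of \cite{BMS1}, $L^g_\tau(x)$ is the first component of the landslide of the pair $(h,g)$ with parameter $e^{2i\tau}$. We quote three results.

\begin{enumerate}
\item[(L1)] There is a constant $k\neq0$, independent of $g$, such that $\partial_\tau L^g_\tau|_{\tau=0}=kX_{F_g}$ \cite{BMS2}.
\item[(L2)] Let $\lambda\neq0$, and let $\tau_n>0$ and $g_n$ satisfy $\tau_n\ell_\gamma(g_n)\to i(\lambda,\gamma)$ for every simple closed curve $\gamma$. Then $L^{g_n}_{\tau_n}(x)\to E_{\epsilon\lambda}(x)$ for every $x\in\T$, where $\epsilon=\pm1$ depends only on orientation conventions \cite{BMS1}.
\item[(L3)] If $\tau\notin\pi\mathbf{Z}$ and $x,y\in\T$, there is a unique $[g]\in\T$ with $L^g_\tau(x)=y$ \cite{BMS1}.
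\end{enumerate}

Replacing $J$ by $-J$ throughout if necessary, we assume $k>0$. The fact (L3) is needed only for Corollary~\ref{KSurfaces}. Our goal is the following.

\begin{Prop}\label{LandslideMonotone}
If $0<\tau<\pi/2$, then $\omega(v,dL^g_\tau(v))>0$ at every point of $\T$ and for every $v\neq0$.
\end{Prop}

We first show that $F_g$ is convex. We then show that $dL^g_\tau/\cos\tau$ extends to a positive path running from $1$ at $\tau=0$ to $-1$ at $\tau=\pi$. Finally we deform $x$ to $[g]$, where this path is a rotation.

\subsection{Convexity}

\begin{Lem}\label{FConvex}
$\Hess F_g$ is positive definite at every point of $\T$.
\end{Lem}

\begin{proof}
Represent $x+tv$ by the metrics $g(b_t\,\cdot,b_t\,\cdot)$, and write $b=b_0$ and $h=g(b\,\cdot,b\,\cdot)$. We apply Subsection~\ref{AccSection} with every $f_t$ equal to the identity. If the source has the metric $g$, the sum of the singular values of $dc_t$ is $\tr b_t$.

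At a point away from $\nu$, take a $g$-orthonormal basis $u_1,u_2$ of eigenvectors of $b$, with eigenvalues $\beta_1,\beta_2$. Then $b^{-1}u_1,b^{-1}u_2$ is $h$-orthonormal. Let $w_1(t),w_2(t)$ be its parallel transport along the path $t\mapsto c_t$. We have
\[
\sum_i\langle w_i(t),dc_t(u_i)\rangle\le\tr b_t ,
\]
with equality at $t=0$. So the second derivatives at $t=0$ satisfy the same inequality. In curvature $-1$,
\[
\nabla_t\nabla_t\,dc_t(u)\big|_{t=0}=\nabla^h_ua+h(\xi,\xi)\,u-h(u,\xi)\,\xi .
\]
Since $\nabla^h=b^{-1}\nabla b$, we have $h(b^{-1}u_i,\nabla^h_{u_i}a)=g(u_i,\nabla_{u_i}(ba))$. Therefore
\[
\frac{d^2}{dt^2}\Big|_{t=0}\tr b_t\;\ge\;\operatorname{div}_g(ba)+\sum_i\beta_i^{-1}\,|u_i\wedge\xi|_h^2
\]
almost everywhere. The field $ba$ is of class $W^{1,1}$ by Lemma~\ref{Acceleration}, so its divergence integrates to zero.

Hence $\Hess F_g(v,v)\ge0$, with equality only if $\xi=0$. In that case Lemma~\ref{Acceleration} shows that the step function $\alpha$ of every fan is continuous. It is then constant, and $v=0$.
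\end{proof}

\subsection{Linearization}

Fix $g$ and $x$, and hence $b$. Let $\B$ be the space of self-adjoint Codazzi endomorphisms $\eta$ with $\tr(b^{-1}\eta)=0$. Since $e_\tau^{-1}=\cos\tau\,b^{-1}-\sin\tau\,J$, every $\eta\in\B$ satisfies
\begin{equation}\label{TraceFree}
\tr(e_\tau^{-1}\eta)=0\qquad\text{for all }\tau .
\end{equation}
So the metric defined by $e_\tau+s\eta$ is hyperbolic to first order in $s$, and we obtain a tangent vector
\[
U_\tau\eta=\bigl[\,g(e_\tau\cdot,\eta\,\cdot)+g(\eta\,\cdot,e_\tau\cdot)\,\bigr]\in T_{[h_\tau]}\T=\HH .
\]

\begin{Lem}\label{Iso}
The map $U_0:\B\to\HH$ is an isomorphism, and
\begin{equation}\label{dL}
(dL^g_\tau)_x=\cos\tau\;U_\tau U_0^{-1}.
\end{equation}
\end{Lem}

\begin{proof}
The derivative $\eta$ of $b$ in a direction $v\in\HH$ belongs to $\B$ and satisfies $U_0\eta=v$. The corresponding derivative of $e_\tau$ is $\cos\tau\,\eta$. So both assertions will follow once $U_0$ is shown to be injective.

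Suppose that $U_0\eta=0$, and put $G=b^{-1}\eta$. Then $G$ is Codazzi for $h$, and $h(G\,\cdot,\cdot)+h(\cdot,G\,\cdot)$ is the Lie derivative of $h$ along a vector field $Y$. Thus $G=\nabla^hY+rJ_h$ for some function $r$, where $J_h=b^{-1}Jb$. On an $h$-orthonormal frame $(u,J_hu)$, the form $d^{\nabla^h}\nabla^hY$ takes the value $J_hY$, and $d^{\nabla^h}(rJ_h)$ takes the value $-\grad_h r$. Hence $Y=-J_h\grad_h r$, and
\[
J_hG=\nabla^h\grad_h r-r\cdot 1 .
\]
Since $\eta$ is $g$-self-adjoint, $\tr(bJ_hG)=\tr(J\eta)=0$. That is,
\[
\tr(b\,\nabla^h\grad_h r)=r\tr b .
\]
The operator $b$ is also $h$-self-adjoint and positive definite. Evaluating at a maximum and at a minimum of $r$, we get $r=0$. So $\eta=0$.
\end{proof}

We put $A_\tau=A_\tau(g,x)=U_\tau U_0^{-1}$. This is defined for all real $\tau$. It is smooth in $(x,\tau)$, because $U_0^{-1}$ is the derivative of $b$ with respect to $x$. The next lemma says that the same space $\B$ serves at every point of a landslide orbit.

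\begin{Lem}\label{Cocycle}
Fix $\tau$, and put $g'=h_{\tau+\pi/2}$ and $x'=[h_\tau]$. Then for all $\sigma$,
\[
L^{g'}_\sigma(x')=L^g_{\tau+\sigma}(x),\qquad
A_\sigma(g',x')\,A_\tau(g,x)=A_{\tau+\sigma}(g,x).
\]
\end{Lem}

\begin{proof}
Let $\phi=\cos\tau\cdot1+\sin\tau\,Jb$, so that $J\phi=e_{\tau+\pi/2}$ and $g'=g(\phi\,\cdot,\phi\,\cdot)$. The endomorphism $\phi$ is Codazzi with determinant one. So $g'$ has connection $\phi^{-1}\nabla\phi$ and complex structure $J'=\phi^{-1}J\phi$. For $\eta\in\B$ put
\[
b'=\phi^{-1}e_\tau,\qquad\eta'=\phi^{-1}\eta .
\]
Both are Codazzi for $g'$. Let $*$ denote the $g$-adjoint. From $bJb=J$ we compute
\[
\phi^*e_\tau=b,\qquad \phi^*\eta=\cos\tau\;\eta-\sin\tau\;Jb^{-1}\eta .
\]
The first operator is self-adjoint and positive definite. The second is self-adjoint, because $b^{-1}\eta$ is trace free. Hence $b'$ and $\eta'$ are $g'$-self-adjoint, and $b'$ is positive definite. Moreover $\det b'=1$ and $g'(b'\cdot,b'\cdot)=h_\tau$, and $\tr(b'^{-1}\eta')=0$ by \eqref{TraceFree}.

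Thus $b'$ is the endomorphism associated with $(g',x')$, and $\eta'$ lies in the corresponding space $\B'$. Finally
\[
\phi\,(\cos\sigma\;b'+\sin\sigma\;J')=\cos\sigma\;e_\tau+\sin\sigma\;e_{\tau+\pi/2}=e_{\tau+\sigma}.
\]
This gives the first identity. It also gives $U'_\sigma\eta'=U_{\tau+\sigma}\eta$ for all $\sigma$, and the second identity follows.
\end{proof}

\begin{Lem}\label{HalfTurn}
The path $A_\tau$ is positive, with $A_0=1$ and $A_\pi=-1$.
\end{Lem}

\begin{proof}
We have $e_\pi=-e_0$ and $h_\pi=h_0$, so $U_\pi=-U_0$. By Lemma~\ref{Cocycle}, and \eqref{dL} applied to $(g',x')$,
\[
\cos\sigma\;A_{\tau+\sigma}=(dL^{g'}_\sigma)_{x'}\circ A_\tau .
\]
Differentiate at $\sigma=0$ and use (L1). The result is
\[
\dot A_\tau=k\,(dX_{F_{g'}})_{x'}\circ A_\tau .
\]
By \eqref{HessEq} and Lemma~\ref{FConvex}, the path is symplectic and positive.
\end{proof}

\subsection{Deformation to the Fuchsian Locus}

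A positive path from $1$ to $-1$ could turn through many half turns. We now show that ours makes only one.

\begin{Lem}\label{Deform}
For all $g$ and $x$, the form $Q_\tau(v)=\omega(v,A_\tau(g,x)v)$ is positive definite for $0<\tau<\pi$.
\end{Lem}

\begin{proof}
Fix $g$, and let $\Omega\subset\T$ be the set of points $x$ for which the assertion holds.

\emph{$\Omega$ is not empty.} If $x=[g]$, then $b=1$ and $h_\tau=g$ for all $\tau$. Hence $U_\tau=\cos\tau\,U_0+\sin\tau\,U_{\pi/2}$, and $A_\tau=\cos\tau\cdot1+\sin\tau\,\dot A_0$. So $Q_\tau(v)=\sin\tau\;\omega(v,\dot A_0v)$, which is positive definite by Lemma~\ref{HalfTurn}.

\emph{$\Omega$ is open.} For every $x$ we have $Q_0=Q_\pi=0$. Thus $Q_\tau/\sin\tau$ extends continuously to $(x,\tau)\in\T\times[0,\pi]$. Its values at the two ends are
\[
\dot Q_0(v)=\omega(A_0v,\dot A_0v),\qquad -\dot Q_\pi(v)=\omega(A_\pi v,\dot A_\pi v).
\]
Both are positive definite by Lemma~\ref{HalfTurn}. So $x\in\Omega$ exactly when the extended form is positive definite on the compact interval $[0,\pi]$, and this is an open condition.

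\emph{$\Omega$ is closed.} At a limit point of $\Omega$, the form $Q_\tau$ is positive semidefinite for all $\tau\in(0,\pi)$. By Lemmas~\ref{HalfTurn} and \ref{NoDegeneration} it is positive definite.

Since $\T$ is connected, $\Omega=\T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{LandslideMonotone}]
By \eqref{dL}, $\omega(v,dL^g_\tau(v))=\cos\tau\;Q_\tau(v)$. This is positive for $0<\tau<\pi/2$ by Lemma~\ref{Deform}.
\end{proof}


\section{Angle Decreasing Families}

In this section we pass from landslides to earthquakes, and apply the resulting inequality to the family in which both laminations are scaled.

\subsection{Monotonicity}

\begin{Th}\label{Monotone}
Let $\lambda\in\ML$. In the shear coordinates of $\nu$,
\begin{align}
\omega\bigl(x-x',\,E_\lambda(x)-E_\lambda(x')\bigr)&\ge0,\label{TwoPoint}\\
\omega\bigl(v,\,(dE_\lambda)_x(v)\bigr)&\ge0\label{OnePoint}
\end{align}
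for all $x,x'\in\T$ and $v\in\HH$. If $\nu$ is adapted to $\lambda$, the inequalities are strict for $x\ne x'$ and for $v\neq0$ respectively.
\end{Th}

\begin{proof}
The cone $\T$ is convex. So for any smooth map $L:\T\to\HH$, putting $v=x-x'$, we have
\begin{equation}\label{Integrate}
\omega\bigl(x-x',L(x)-L(x')\bigr)=\int_0^1\omega\bigl(v,dL_{x'+sv}(v)\bigr)\,ds .
\end{equation}
We may assume $\lambda\ne0$. By Thurston's compactification of $\T$, there are $g_n$ and $\tau_n\to0$ as in (L2). By Proposition~\ref{LandslideMonotone} and \eqref{Integrate}, the maps $L^{g_n}_{\tau_n}$ satisfy the analogue of \eqref{TwoPoint} for large $n$. Hence so does their pointwise limit $E_{\epsilon\lambda}$. Letting $x'$ tend to $x$ along a line, we get \eqref{OnePoint} for $E_{\epsilon\lambda}$.

To find the sign, apply this to $t\lambda$ and differentiate at $t=0$. By (E2) and \eqref{HessEq}, $\epsilon\Hess\ell_\lambda\ge0$ for every $\lambda$. So $\epsilon=1$ by Proposition~\ref{LengthConvex}, and both weak inequalities are proved.

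Suppose now that $\nu$ is adapted to $\lambda$. By (E2) and Proposition~\ref{LengthConvex}, the path $t\mapsto(dE_{t\lambda})_x$ is positive. It satisfies \eqref{OnePoint} for all $t\in(0,\infty)$. Lemma~\ref{NoDegeneration} makes \eqref{OnePoint} strict, and \eqref{Integrate} then makes \eqref{TwoPoint} strict.
\end{proof}

\subsection{Local Rigidity}

\begin{Cor}\label{LocalRigidity}
Let $\lambda\neq0$, and let $x$ be a fixed point of $E_\mu\circ E_\lambda$. Then the differential of $E_\mu\circ E_\lambda$ at $x$ has no positive real eigenvalue.
\end{Cor}

\begin{proof}
Choose $\nu$ adapted to $\lambda$. Suppose that $v\neq0$, that $w=dE_\lambda(v)$, and that $dE_\mu(w)=\rho v$ with $\rho>0$. Theorem~\ref{Monotone} gives $\omega(v,w)>0$, and also $\rho\,\omega(w,v)\ge0$. This is a contradiction.
\end{proof}

\begin{Rem}
This corollary plays the part that the theorem of Hodgson and Kerckhoff plays in \cite{Kojima}. With the compactness and the uniqueness for small laminations in \cite{BS}, one could now finish as in \cite{Kojima}, by decreasing the bending of two given manifolds until they coincide and then retracing the path. Inequality \eqref{TwoPoint} gives a shorter way.
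\end{Rem}

\subsection{Proof of Theorem and Corollaries}

\begin{proof}[Proof of Theorem]
Choose $\nu$ adapted to $\lambda$, and let $t>0$. A fixed point of $E_{t\mu}\circ E_{t\lambda}$ exists by Theorem~\ref{Existence}. Suppose that $x\neq x'$ are both fixed, and put $y=E_{t\lambda}(x)$ and $y'=E_{t\lambda}(x')$. Theorem~\ref{Monotone}, applied to $t\lambda$ and to $t\mu$, gives
\[
\omega(x-x',y-y')>0,\qquad\omega(y-y',x-x')\ge0 .
\]
This is impossible, since $\omega$ is skew. So the fixed point $x(t)$ is unique. The statement on eigenvalues is Corollary~\ref{LocalRigidity}.

It remains to study the dependence on $t$. Put
\[
R(t,x)=\frac{E_{t\lambda}(x)-E_{-t\mu}(x)}{t}\in\HH .
\]
By (E1) and (E2), $R$ extends analytically to $\R\times\T$, with $R(0,\cdot)=X_{\ell_\lambda+\ell_\mu}$. For $t>0$ the only zero of $R(t,\cdot)$ is $x(t)$. A vector in the kernel of $\partial_xR$ at this zero is fixed by the differential of $E_{t\mu}\circ E_{t\lambda}$, so it vanishes by Corollary~\ref{LocalRigidity}. For $t=0$, the minimum point given by (E4) is a zero of $R(0,\cdot)$, and $\partial_xR$ is invertible there by \eqref{HessEq} and Proposition~\ref{LengthConvex}.

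The implicit function theorem now gives an analytic arc of zeros through each of these points. By uniqueness, every such arc agrees with $x(t)$ for $t>0$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Bending}]
By Theorem~\ref{MessTh} and the Theorem, the map $(x,y)\mapsto(\lambda_+,\lambda_-)$ is a bijection from the complement of the diagonal in $\T\times\T$ onto the set of filling pairs. It is continuous by (E3). Since $\ML$ is a topological manifold of the same dimension as $\T$, invariance of domain shows that it is a homeomorphism.

The required family is $\bigl(x(t),E_{2t\lambda_+}(x(t))\bigr)$, where $x(t)$ is the path of the Theorem for the pair $(2\lambda_+,2\lambda_-)$. At $t=0$ it lies on the diagonal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{KSurfaces}]
Lemma~\ref{Cocycle} with $\tau=\pi/2$ gives
\begin{equation}\label{Swap}
L^g_\sigma([h])=L^h_{\sigma-\pi/2}([g]) .
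\end{equation}
So for $|\tau|<\pi/2$ the map $L^g_\tau$ is bijective by (L3). It is a diffeomorphism by \eqref{dL} and Lemma~\ref{HalfTurn}. For $0<\tau<\pi/2$, put
\[
\Phi_{g,\tau}=L^g_\tau\circ(L^g_{-\tau})^{-1}.
\]
Its differential is $A_\tau A_{-\tau}^{-1}$, which by Lemma~\ref{Cocycle} has the form $A_{2\tau}(g',x')$. By Lemma~\ref{Deform} and \eqref{Integrate}, $\Phi_{g,\tau}$ satisfies the strict form of \eqref{TwoPoint}. As in the proof of the Theorem, a composition of two such maps has at most one fixed point.

Write $K_\pm=-1/\cos^2\tau_\pm$ with $0<\tau_\pm<\pi/2$. The induced metric of $S_\pm(K_\pm)$ is $\cos^2\tau_\pm\,h_\pm$, and its third fundamental form is $\sin^2\tau_\pm\,g_\pm$, with $h_\pm$ and $g_\pm$ hyperbolic. By the anti-de Sitter description of landslides in \cite{BMS1}, the two components of the holonomy are, in a fixed order,
\begin{align*}
x&=L^{g_+}_{-\tau_+}([h_+])=L^{g_-}_{\tau_-}([h_-]),\\
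y&=L^{g_+}_{\tau_+}([h_+])=L^{g_-}_{-\tau_-}([h_-]).
\end{align*}
Thus $y=\Phi_{g_+,\tau_+}(x)$ and $x=\Phi_{g_-,\tau_-}(y)$, so the third fundamental forms determine $(x,y)$. By \eqref{Swap} and the $\pi$-periodicity of landslides, we also have $x=\Phi_{h_+,\pi/2-\tau_+}(y)$ and $y=\Phi_{h_-,\pi/2-\tau_-}(x)$. So the induced metrics determine $(x,y)$ as well.
\end{proof}


\begin{thebibliography}{99}

\bibitem{BBZ} T.~Barbot, F.~B\'eguin and A.~Zeghib, \emph{Prescribing Gauss curvature of surfaces in 3-dimensional spacetimes: application to the Minkowski problem in the Minkowski space}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara and J.~Souto, \emph{Shearing coordinates and convexity of length functions on Teichm\"uller space}, Amer. J. Math. \textbf{135} (2013).

\bibitem{Bonahon} F.~Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. \textbf{5} (1996).

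\bibitem{BO} F.~Bonahon and J.-P.~Otal, \emph{Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. \textbf{160} (2004).

\bibitem{BMS1} F.~Bonsante, G.~Mondello and J.-M.~Schlenker, \emph{A cyclic extension of the earthquake flow I}, Geom. Topol. \textbf{17} (2013).

\bibitem{BMS2} F.~Bonsante, G.~Mondello and J.-M.~Schlenker, \emph{A cyclic extension of the earthquake flow II}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{BMS3} F.~Bonsante, G.~Mondello and J.-M.~Schlenker, \emph{Minimizing immersions of a hyperbolic surface in a hyperbolic 3-manifold}, Amer. J. Math. \textbf{145} (2023).

\bibitem{BS} F.~Bonsante and J.-M.~Schlenker, \emph{Fixed points of compositions of earthquakes}, Duke Math. J. \textbf{161} (2012).

\bibitem{DMS} J.~Danciger, S.~Maloni and J.-M.~Schlenker, \emph{Polyhedra inscribed in a quadric}, Invent. Math. \textbf{221} (2020).

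\bibitem{DS1} B.~Dular and J.-M.~Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by their pleating lamination}, arXiv:2403.10090.

\bibitem{DS2} B.~Dular and J.-M.~Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396.

\bibitem{Ekeland} I.~Ekeland, \emph{Convexity Methods in Hamiltonian Mechanics}, Springer, 1990.

\bibitem{Gendulphe} M.~Gendulphe, \emph{Derivatives of length functions and shearing coordinates on Teichm\"uller spaces}, preprint, 2015.

\bibitem{HK} C.~Hodgson and S.~Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. \textbf{48} (1998).

\bibitem{Kerckhoff83} S.~Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983).

\bibitem{Kerckhoff85} S.~Kerckhoff, \emph{Earthquakes are analytic}, Comment. Math. Helv. \textbf{60} (1985).

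\bibitem{Kerckhoff92} S.~Kerckhoff, \emph{Lines of minima in Teichm\"uller space}, Duke Math. J. \textbf{65} (1992).

\bibitem{Kojima} S.~Kojima, \emph{Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. \textbf{49} (1998).

\bibitem{Labourie} F.~Labourie, \emph{Surfaces convexes dans l'espace hyperbolique et $\mathbf{CP}^1$-structures}, J. London Math. Soc. \textbf{45} (1992).

\bibitem{Mess} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, preprint, 1990; Geom. Dedicata \textbf{126} (2007).

\bibitem{Schoen} R.~Schoen, \emph{The role of harmonic mappings in rigidity and deformation problems}, in Complex Geometry (Osaka, 1990), Dekker, 1993.

\bibitem{SB} Y.~S\"ozen and F.~Bonahon, \emph{The Weil--Petersson and Thurston symplectic forms}, Duke Math. J. \textbf{108} (2001).

\bibitem{Theret} G.~Th\'eret, \emph{Convexity of length functions and Thurston's shear coordinates}, preprint, 2014.

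\bibitem{Wolpert} S.~Wolpert, \emph{On the symplectic geometry of deformations of a hyperbolic surface}, Ann. of Math. \textbf{117} (1983).

\end{thebibliography}

\end{document}
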